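\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fo}{\mathfrak{o}}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Hilbert's 17\textsuperscript{th} problem with $2n$ squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Pfister, $2^n$ squares of rational functions suffice to represent a positive semidefinite polynomial in $n$ variables over a real closed field. For polynomials of low degree, Benoist lowered this bound to $2^n-1$, and Benoist and Wittenberg to $2^{n-1}$.

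We prove that $2n$ squares suffice, in every degree and over every real closed field. The same bound holds for the Pythagoras number of any field of transcendence degree $n\geq 1$ over a real closed field.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection{Hilbert's 17\textsuperscript{th} problem}

Fix a real closed field $\R$ and an integer $n\geq 1$, and let $f\in\R[X_1,\dots,X_n]$ be positive semidefinite, that is, nonnegative on $\R^n$. Artin \cite{Artin} proved that $f$ is a sum of squares in $\R(X_1,\dots,X_n)$, and Pfister \cite[Theorem 1]{Pfister17} bounded the number of squares by $2^n$.

Smaller bounds have been obtained under restrictions on the degree $d$ of $f$. Benoist \cite[Theorem 0.1]{Benoist} showed that $2^n-1$ squares are enough if $d\leq 2n-2$, and also if $d=2n$ when $n$ is even, $3$ or $5$. Benoist and Wittenberg \cite[\S 1.3]{BW} showed that $2^{n-1}$ squares are enough if $2\leq d\leq n$ and $(d,n)\neq(2,2)$. We remove the restriction on the degree, and replace these exponential bounds by a linear one.

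\begin{thm}\label{main}
Every positive semidefinite polynomial $f\in\R[X_1,\dots,X_n]$ is a sum of $2n$ squares in $\R(X_1,\dots,X_n)$.
\end{thm}

This is stronger than the theorem of \cite{Benoist} for every $n\geq 3$. For $n=2$, it is Pfister's bound, which cannot be improved in degree $6$ by the work of Cassels, Ellison and Pfister \cite{CEP}.

\subsection{Pythagoras numbers and levels}

We write $p(K)$ for the Pythagoras number of a field $K$: the number of squares needed to express all sums of squares in $K$. In view of Artin's theorem, Theorem \ref{main} is a particular case of the following.

\begin{thm}\label{pyth}
If $K$ is an extension of $\R$ of transcendence degree at most $n$, where $n\geq 1$, then $p(K)\leq 2n$.
\end{thm}

Pfister asked whether $p(\R(X_1,\dots,X_n))=2^n$ (\cite[\S 4, Problem 1]{PfisterICM}; see also \cite[Question 0.2]{Benoist} and \cite[Question 7.19]{BW}). The answer is thus negative for all $n\geq 3$. This paper only deals with upper bounds, and we do not prove that $2n$ is optimal when $n\geq 3$. The classical lower bound $n+2$, valid for $n\geq 2$ \cite[p.~97]{Pfisterbook}, shows that the growth is linear.

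If $-1$ is a sum of squares in $K$, the least number of squares required is the level of $K$, and is a power of $2$ \cite[Satz 4]{PfisterStufe}. Theorem \ref{pyth} therefore implies:

\begin{cor}\label{level}
Let $K$ be as in Theorem \ref{pyth}. If $K$ is not formally real, its level is at most $2^{\lfloor\log_2 n\rfloor+1}$.
\end{cor}

Here, Pfister's bound is $2^n$ \cite[Theorem 2]{Pfister17}. It was divided by $2$ for uniruled varieties of even dimension or of dimension $3$ in \cite[\S 1.3]{BW}, and for some varieties of dimension $5$ or $7$ by Wu \cite[\S 8.5]{Wu}. Over $\RR$, Beraldo \cite{Beraldo} proved that function fields of transcendence degree $n$ that are not formally real are $C_n$. His theorem applies to all quadratic forms, but again gives $2^n$ for the level.

As Theorem \ref{main} covers non-archimedean real closed fields, it comes with degree bounds, even over $\RR$. We do not make them explicit.

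\begin{cor}\label{degrees}
For all $n\geq 1$ and $d\geq 0$, there is an integer $D(n,d)$, independent of $\R$, such that every positive semidefinite $f\in\R[X_1,\dots,X_n]$ of degree $\leq d$ satisfies $fg_0^2=g_1^2+\dots+g_{2n}^2$ for polynomials $g_j$ of degree $\leq D(n,d)$ with $g_0\neq 0$.
\end{cor}

\subsection{Strategy of the proof}

We denote by $[c_0,\dots,c_k]$ the quadratic form $\langle c_0,c_0,\dots,c_k,c_k\rangle$. We must show that $[-f,1,\dots,1]$, with $n$ entries equal to $1$, is isotropic. By Springer's theorem, we may pass to extensions of odd degree, and we do so repeatedly.

The first half of the proof is an isotropy criterion (Proposition \ref{criterion}). The form $[c_0,\dots,c_k]$ is isotropic if there is a function $b$ such that the pair $((c_0:\dots:c_k),b)$ never specializes into the product of the standard simplex and of the real projective line. It follows from a representation theorem for polynomials that are positive on this product (Proposition \ref{simplex}), proved by induction on $k$ with the coefficients of the polynomial as parameters. The induction hypothesis provides solutions over a finite extension, which may have even degree. Joining our polynomial by a segment to one that does not depend on the new variable, we obtain a curve with a rational point, and we find on it a point of odd degree that solves the problem up to a small error. Witt's theorem on real curves absorbs the error in the two new squares.

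The second half (Proposition \ref{avoid}) constructs $b$ and the $c_j$, where $c_0$ is $-f$ times a square and $c_1,\dots,c_n$ are sums of two squares. A complex variety of dimension $n$ has real dimension $2n$, so it avoids a locus defined by $2n+1$ general reality conditions. One of them gives $b$. We merge the other ones in pairs, by polynomial approximation. This is where the number $2n$ comes from.

\subsection{Structure of the paper}

Section \ref{s1} collects facts on approximation and on \'etale neighbourhoods, and Section \ref{s2} proves a version of Witt's theorem in families. The representation theorem occupies Section \ref{s3}. These three sections take place over $\RR$. We move to non-archimedean fields in Section \ref{s4}, which contains the isotropy criterion. Section \ref{s5} constructs the functions to which it applies, and Section \ref{s6} concludes.

\medskip

{\it Conventions.} Fields have characteristic $0$, and varieties are separated schemes of finite type. We use the following facts, for which see \cite{Lam}. The isometry class of $[c_0,\dots,c_k]$ does not change when some $c_j$ is multiplied by a nonzero sum of two squares; hence the set of its values is stable under multiplication and division by such sums. A nondegenerate isotropic form represents every element. Finally, a form that is isotropic, or that represents a given element, over an extension of odd degree already does so over the base field (Springer's theorem \cite[Theorem VII.2.7]{Lam}).

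\section{\'Etale neighbourhoods}\label{s1}

\subsection{Polynomial approximation}

The next lemma is a simple case of Bishop's generalization of the Stone--Weierstrass theorem \cite{Bishop}.

\begin{lem}\label{approx}
Let $S\subset\CC^M$ be compact and stable under complex conjugation. Assume that some polynomial map $\pi:\CC^M\to\CC^r$ sends $S$ to $\RR^r$, with finite fibers on $S$. Then every continuous $\varphi:S\to\CC$ with $\varphi(\bar y)=\overline{\varphi(y)}$ is a uniform limit of polynomials with real coefficients.
\end{lem}

\begin{proof}
Fix $\varepsilon>0$. For $x\in\pi(S)$, choose a complex polynomial $Q_x$ equal to $\varphi$ on $S\cap\pi^{-1}(x)$. By compactness, $|Q_x-\varphi|<\varepsilon$ above a neighbourhood of $x$ in $\pi(S)$. If $(\chi_x)$ is a finite partition of unity subordinate to these neighbourhoods, $\sum(\chi_x\circ\pi)Q_x$ is $\varepsilon$-close to $\varphi$. Approximating the $\chi_x$ by Weierstrass' theorem, we find a complex polynomial that is $2\varepsilon$-close to $\varphi$. The polynomial with conjugate coefficients is $2\varepsilon$-close as well, and we take the mean of the two.
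\end{proof}

\subsection{Neighbourhoods of convex bodies}

A \emph{convex body} is a compact convex subset $C\subset\RR^M$ with nonempty interior. An \emph{\'etale neighbourhood} of $C$ is an integral variety $V$ over $\RR$ together with an \'etale morphism $V\to\Aff^M_{\RR}$ and a continuous section $C\to V(\RR)$. This is the point of view of Artin and Mazur on Nash functions \cite{AM}. We regard $C$ as a subset of $V(\RR)$. It is Zariski-dense in $V$, and $V$ is geometrically integral. To \emph{refine} $V$ is to replace it by an \'etale neighbourhood that maps to it, compatibly with all the data, and to pull back the objects at hand.

\begin{lem}\label{refine}
Let $V$ be an \'etale neighbourhood of $C$, and let $H\to V$ (resp.\ $H\to V_{\CC}$) be an \'etale morphism of varieties. After refining $V$, a given continuous section $C\to H(\RR)$ (resp.\ $C\to H(\CC)$) is the restriction of an algebraic section.
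\end{lem}

\begin{proof}
In the first case, replace $V$ by the connected component of $H$ containing the image of $C$. In the second, apply the first case to the Weil restriction of $H$ along $V_{\CC}\to V$, which exists because $H$ is quasi-affine, and is \'etale over $V$.
\end{proof}

For instance, an element of $\RR(V)$ that is regular and positive along $C$ becomes a square after refining $V$.

\begin{lem}\label{normalform}
Let $V$ be an \'etale neighbourhood of $C\subset\RR^M$. Then $V$ is birational over $\Aff^M_{\RR}$ to a hypersurface $\{P(\xi,\theta)=0\}\subset\Aff^M_{\RR}\times\Aff^1_{\RR}$, where $P$ is irreducible, is monic in $\theta$, and has the following property. For all $\xi\in C$, exactly one root $\theta_0(\xi)$ of $P(\xi,\cdot)$, counted with multiplicity, satisfies $|\theta|\leq 1/4$, and all the other complex roots satisfy $|\theta-1|\leq 1/4$.
\end{lem}

\begin{proof}
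By Zariski's main theorem, $V$ is open in the normalization $\overline{V}$ of $\Aff^M_{\RR}$ in $\RR(V)$. The inverse image $S\subset\overline{V}(\CC)$ of $C$ is compact, and the image of the section is open and closed in $S$. By Lemma \ref{approx}, there is $\theta\in\cO(\overline{V})$ with $|\theta|\leq 1/4$ on this image and $|\theta-1|\leq 1/4$ on the rest of $S$. Let $P$ be the characteristic polynomial of $\theta$. The assertion on the roots holds outside of the branch locus of $\overline{V}\to\Aff^M_{\RR}$, hence on all of $C$ by continuity. As $P$ is a power of the minimal polynomial of $\theta$ and $P(\xi,\cdot)$ has a simple root, $P$ is irreducible and $\theta$ generates $\RR(V)$.
\end{proof}

The function $\theta_0$ is real-valued, and is analytic in a neighbourhood of $C$.

\section{Witt's theorem in families}\label{s2}

Witt \cite{Witt} proved that a nonnegative function on a real curve is a sum of two squares. We need a version with parameters, in which the curves may degenerate arbitrarily. It requires a topological hypothesis.

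\begin{prop}\label{witt}
Let $V$ be an \'etale neighbourhood of a convex body $C$, and set $F:=\RR(V)$. Let $E$ be the function field of a smooth projective curve over $F$, and let $t,u\in E$. Assume that:
\begin{enumerate}[(i)]
\item The curve has an $F$-point at which $u$ is regular, and the value $u_0\in F$ of $u$ at this point is regular and positive along $C$.
\item There are an integral variety $X$ over $V$ with function field $E$, on which $t$ and $u$ are regular, and an open neighbourhood $\Omega$ of $C$ in $V(\CC)$, such that no point of $X(\CC)$ above $\Omega$ satisfies both $t\in\RR$ and $u\in\RR_{<0}$.
\end{enumerate}
Then, after refining $V$, the function $u$ is a sum of two squares in $E$.
\end{prop}

By (i), the curve is geometrically integral. Thus $E$ remains a field when $V$ is refined, and $\overline{E}:=E\otimes_F\overline{F}$ is a field.

\begin{proof}
We may assume that $\Omega$ is connected. We may also shrink $X$ so that $u$ is invertible, and so that $\pi:X\to V^\circ$ is smooth for a dense open subset $V^\circ\subset V$ over which $R^1\pi_*\ZZ/2$ is locally constant and commutes with base change \cite[Th.\ finitude, Th\'eor\`eme 1.9]{SGA45}. We identify \'etale and singular cohomology of complex varieties \cite[XVI, Th\'eor\`eme 4.1]{SGA4}. Set $\Omega^\circ:=\Omega\cap V^\circ(\CC)$.

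By (ii), the closed subset $\{u\in\RR_{<0}\}$ of $\pi^{-1}(\Omega^\circ)$ is the disjoint union of two closed subsets $\Gamma_+$ and $\Gamma_-$, according to the sign of $\Ima(t)$. Away from their union, the principal square root trivializes the double cover defined by $\sqrt{u}$. Glue this cover, taken over the complement of $\Gamma_-$, with the trivial cover of the complement of $\Gamma_+$. We obtain a class $\gamma_+\in H^1(\pi^{-1}(\Omega^\circ),\ZZ/2)$. Exchanging the signs gives a class $\gamma_-$, and $\gamma_++\gamma_-$ is the class $(u)$ of $u$.

Let $H\to V^\circ_{\CC}$ be the finite \'etale cover representing $R^1\pi_*\ZZ/2$, and let $\overline{H}$ be the normalization of $V_{\CC}$ in $H$. The class $\gamma_+$ defines a holomorphic section $s:\Omega^\circ\to H(\CC)$. Since $\overline{H}\to V_{\CC}$ is finite, Riemann's extension theorem extends it to $s:\Omega\to\overline{H}(\CC)$. For $v\in\Omega$, the analytic local ring of $\overline{H}$ at $s(v)$ is a domain by normality, is finite over that of $V_{\CC}$ at $v$, and retracts onto it. The two rings are therefore equal, and $\overline{H}\to V_{\CC}$ is \'etale along $s(\Omega)$. By Lemma \ref{refine}, we may assume that $s|_C$ is the restriction of an algebraic section.

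The generic value of this section is a Galois-invariant class in $H^1(\overline{E},\ZZ/2)$. Write $F_{\CC}:=F(\sqrt{-1})$ and $E_{\CC}:=E(\sqrt{-1})$. In the Hochschild--Serre exact sequence
$$H^1(E_{\CC},\ZZ/2)\to H^1(\overline{E},\ZZ/2)^{\Gal(\overline{F}/F_{\CC})}\to H^2(F_{\CC},\ZZ/2)\to H^2(E_{\CC},\ZZ/2),$$
the last arrow is injective because the curve has a rational point. Our class thus comes from a function $\ell\in E_{\CC}^*$. Let $\bar\ell$ be its conjugate. Shrink $X$ and $V^\circ$, keeping the properties required above, so that $\ell$ and $\bar\ell$ are invertible on $X_{\CC}$.

Choose $v\in C\cap V^\circ(\RR)$. On the fiber $X_v(\CC)$, one has $(\ell)=\gamma_+$. Complex conjugation acts on this fiber and exchanges $\Gamma_+$ and $\Gamma_-$, so that $(\bar\ell)=\gamma_-$. Hence $(u\ell\bar\ell)$ vanishes on this fiber. As $R^1\pi_*\ZZ/2$ is locally constant, it vanishes on the geometric generic fiber. It follows that $u\ell\bar\ell\in\kappa E^{*2}$ for some $\kappa\in F^*$.

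We have shown that $u/\kappa$ is a sum of two squares in $E$. Since $-1$ is not a square in $F$, both squares are regular at the point given by (i), and $u_0/\kappa$ is a sum of two squares in $F$. After refining $V$ so that $u_0$ is a square, $\kappa$ and $u$ are sums of two squares.
\end{proof}

\section{Polynomials that are positive on a simplex}\label{s3}

\subsection{The representation theorem}

Fix an odd integer $d\geq 1$ and an integer $e\geq 0$. For $k\geq 0$, let $\cP_k$ be the real vector space of polynomials $g(x_0,\dots,x_k,w)$ that are homogeneous of degree $d$ in the $x_j$ and have degree $\leq 2e$ in $w$. Let
$$\Delta_k:=\Big\{(x_0,\dots,x_k)\in\RR_{\geq 0}^{k+1}\ \Big|\ \sum x_j=1\Big\}$$
be the standard simplex, which we also view as a subset of $\PP^k(\CC)$. We denote by $\cP_k^+\subset\cP_k$ the open convex cone of those $g$ such that $g/(1+w^2)^e$ is positive on $\Delta_k\times\PP^1(\RR)$.

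If $L$ is a field containing $\RR$, we say that $g\in\cP_k\otimes L$ is \emph{represented over $L$} if it is a value, possibly zero, of the form $[x_0,\dots,x_k]$ over $L(x_0,\dots,x_k,w)$.

\begin{lem}\label{spec}
Let $A$ be a regular local $\RR$-algebra and let $g\in\cP_k\otimes A$. If $g$ is represented over the fraction field of $A$, its reduction is represented over the residue field of $A$.
\end{lem}

\begin{proof}
By induction on the dimension, we may assume that $A$ is a discrete valuation ring. Consider the Gauss extension of its valuation to the field of rational functions in $x_0,\dots,x_k,w$, and a vector at which $[x_0,\dots,x_k]$ takes the value $g$. If this vector is integral, we reduce it. If not, rescaling and reducing it shows that the form is isotropic, hence universal, over the residue field.
\end{proof}

\begin{prop}\label{simplex}
Every convex body $C\subset\cP_k^+$ has an \'etale neighbourhood $V$ such that the tautological polynomial $g\in\cP_k\otimes\cO(V)$ is represented over $\RR(V)$.
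\end{prop}

The proof, by induction on $k$, fills the rest of the section. We start with the affine space $V=\cP_k$, refine it finitely many times, and always set $F:=\RR(V)$.

Let $g_\infty(w)$ be the coefficient of $x_k^d$ in $g$. For $v$ in a neighbourhood of $C$ in $V(\CC)$, the function $g_\infty(w)/(1+w^2)^e$ has positive real part on $\PP^1(\RR)$. Apply Proposition \ref{witt} with $E=F(w)$, $t=w$, $u=g_\infty$ and the point $w=0$. After refining $V$,
\begin{equation}\label{leading}
g_\infty\text{ is a sum of two squares in }F(w).
\end{equation}
As $d$ is odd, this settles the case $k=0$. From now on, $k\geq 1$.

\subsection{Making the polynomial positive along a whole line}

Let us set $s:=x_0+\dots+x_{k-1}$, and replace the variable $x_k$ by $t:=x_k/s$. Define two elements of $\cP_{k-1}\otimes F(t)$ by
$$\hat g:=(1+t^2)^{-(d-1)/2}\,g(x_0,\dots,x_{k-1},st,w)\qquad\text{and}\qquad\xi_0:=g_\infty s^d.$$
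For $v\in C$, one has $\xi_0\in\cP_{k-1}^+$, and $\hat g\in\cP_{k-1}^+$ when $t\geq 0$. It is essential for what follows that $\xi_0$ does not depend on $t$. Since $\xi_0$ is the coefficient of $t^d$ in $g(x_0,\dots,x_{k-1},st,w)$, the difference $\hat g-t\xi_0$ is regular on $\PP^1(\RR)$, including at infinity.

\begin{lem}\label{line}
There exists $\sigma\in\RR(t)$, regular and positive on $\PP^1(\RR)$, such that $\xi_1:=\hat g-t\sigma\xi_0$ is regular on $\PP^1(\RR)$ and lies in $\cP_{k-1}^+$ for all $(v,t)\in C\times\PP^1(\RR)$.
\end{lem}

\begin{proof}
Let $\mu(t)$ be the maximum of $-(\hat g-t\xi_0)/\xi_0$ on $C\times\Delta_{k-1}\times\PP^1(\RR)$. It is a continuous function of $t\in\PP^1(\RR)$, and $\mu(t)<t$ for $t\geq 0$. If $\varepsilon>0$ is small, $c:=\max(0,\mu+\varepsilon)$ vanishes near $t=0$, and satisfies $c>\mu$ and $c/t<1$ on $\PP^1(\RR)$. Write $c=c_1t^2/(1+t^2)$ with $c_1$ continuous. By the Stone--Weierstrass theorem, we may replace $c_1$ by a rational function regular on $\PP^1(\RR)$ while keeping both inequalities. Take $\sigma:=1-c/t$, so that $\xi_1=(\hat g-t\xi_0)+c\xi_0$.
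\end{proof}

Let $U\subset\PP^1_{\RR}$ be a Zariski-open subset containing $\PP^1(\RR)$ on which $\sigma$ and $\xi_1$ are regular. For a new variable $z$, set $\xi_z:=(1-z)\xi_0+z\xi_1$. Then
\begin{equation}\label{identity}
\hat g=\frac{\xi_z}{z}+u\,t\xi_0,\qquad\text{where}\quad u:=\sigma+\frac{z-1}{zt}.
\end{equation}
Fix $\eta\in(0,1/2)$ such that $\sigma>2\eta$ on $\PP^1(\RR)$. For $t\in\RR^*$ and $z\in\RR$,
\begin{equation}\label{positive}
|z-1|\leq\eta\min(1,|t|)\quad\Longrightarrow\quad z>0\text{ and }u>0.
\end{equation}

\subsection{A root of odd degree}

The induction hypothesis enters in the next lemma.

\begin{lem}\label{odd}
After refining $V$, there is a polynomial $G(t,z)\in\cO(V\times U)[z]$, with leading coefficient in $\RR^*$, such that:
\begin{enumerate}[(i)]
\item $G(0,1)=0$ in $\cO(V)$, and $|\partial_tG(0,1)|<\eta\,|\partial_zG(0,1)|$ on $C$.
\item For $(v,t)\in C\times\PP^1(\RR)$, the real roots of $G$ satisfy $|z-1|\leq\frac{\eta}{2}\min(1,|t|)$.
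\item $G$ has a root $z$ such that $E:=F(t,z)$ has odd degree over $F(t)$, and such that $\xi_z$ is represented over $E$.
\end{enumerate}
\end{lem}

\begin{proof}
{\it Construction of $G$.} As $\cP_{k-1}^+$ is open and convex, there are $\delta>0$ and a convex body $C'\subset\cP_{k-1}^+$ that contains $\xi_z$ for all $(v,t,z)\in C\times\PP^1(\RR)\times J$, where $J:=[-\delta,1+\delta]$. Apply the induction hypothesis to $C'$, and let $P$ and $\theta_0$ be given by Lemma \ref{normalform} for the resulting \'etale neighbourhood. Applying Lemma \ref{spec} to the local rings of the smooth variety $\{P=0,\ \partial_\theta P\neq 0\}$ shows that, for every field $L\supset\RR$,
\begin{equation}\label{simple}
\xi\in\cP_{k-1}\otimes L\text{ is represented over }L\text{ if }P(\xi,\cdot)\text{ has a simple root in }L.
\end{equation}
By Lemma \ref{refine}, we may assume that the functions $\theta_0(\xi_0)$ and $\theta_0(\xi_1|_{t=0})$ on $C$ are the restrictions of elements $\vartheta_0$ and $\vartheta_1$ of $\cO(V)$. In particular, $\vartheta_0$ is a simple root of $P(\xi_0,\cdot)$.

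Let $\varepsilon>0$ be small. Runge's theorem provides $\psi\in\RR[\theta]$ with $|\psi|\leq\varepsilon$ for $|\theta|\leq 1/3$, and $|\psi-1|\leq\varepsilon$ for $|\theta-1|\leq 1/3$. For a large integer $m$, set
\begin{gather*}
\beta(z):=\tfrac12\big(1+(2z-1)^{2m}\big),\\
h(z,\theta):=\psi(\theta)-(1-z)\psi(\vartheta_0)-z\psi(\vartheta_1)+z(z-1)\beta(z).
\end{gather*}
The product of the $h(z,\theta)$ over the roots $\theta$ of $P(\xi_z,\cdot)$ belongs to $\cO(V\times U)[z]$. It vanishes at $z=0$ because $h(0,\vartheta_0)=0$, and we write it $zG$.

Let $D$ be the total degree of $P$. The roots of $P(\xi_z,\cdot)$ grow at most like $|z|^D$ at infinity, both in the sense of the valuations above $z=\infty$ and in absolute value, uniformly on $C\times\PP^1(\RR)$. We take $2m\geq D\deg\psi$, so that
\begin{equation}\label{poles}
h/z^{2m+2}\text{ takes the value }2^{2m-1}\text{ at all places above }z=\infty.
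\end{equation}
The leading coefficient of $G$ is then in $\RR^*$. Since $|2z-1|\geq 1+2\delta$ on $\RR\setminus J$, increasing $m$ ensures that the last term of $h$ is larger in absolute value than the sum of the other ones for $z\in\RR\setminus J$. Hence $G$ has no root in $\RR\setminus J$ when $(v,t)\in C\times\PP^1(\RR)$.

\smallskip

{\it Proof of (i) and (ii).} We work on $C\times\PP^1(\RR)\times J$. The constants implicit in the notation $O(\varepsilon)$ do not depend on $\psi$ or $m$. One has $z(z-1)\beta(z)\geq-1/4$ on $\RR$. The factors of $zG$ that come from roots other than $\theta_0(\xi_z)$ therefore have real part $\geq 3/4-O(\varepsilon)$, and their product is an analytic function without zeros. The remaining factor is $z\big(r+(z-1)\beta(z)\big)$, where
$$r:=z^{-1}\big(\psi(\theta_0(\xi_z))-(1-z)\psi(\vartheta_0)-z\psi(\vartheta_1)\big).$$
The expression in parentheses vanishes for $z=0$. By Cauchy's estimates for $\psi$ on $[-1/4,1/4]$, it is $O(\varepsilon)$ along with its derivatives of order $\leq 2$ on $\PP^1(\RR)\times J$. Hence $r$ is smooth, and is $O(\varepsilon)$ along with its first derivatives. Moreover, $r$ vanishes at $(t,z)=(0,1)$ by the choice of $\vartheta_1$. Consequently,
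$$|r|\leq O(\varepsilon)\big(|z-1|+\min(1,|t|)\big).$$
At a root of $G$, one has $|z-1|\leq 2|r|$ because $\beta\geq 1/2$. This gives (ii) if $\varepsilon$ is small. At $(t,z)=(0,1)$, the function $r+(z-1)\beta(z)$ vanishes, and its derivatives with respect to $t$ and $z$ are $O(\varepsilon)$ and $1+O(\varepsilon)$. This gives (i), as $C$ is Zariski-dense in $V$.

\smallskip

{\it Proof of (iii).} The plane curve $\{P(\xi_z,\theta)=0\}$ over $F(t)$ has the smooth rational point $y_0=(0,\vartheta_0)$, at which $z$ is a uniformizer. Let $Y$ be the smooth projective model of the irreducible component that contains it. As $\partial_\theta P$ is not identically zero on $Y$, \eqref{simple} shows that $\xi_z$ is represented over the function field of $Y$. By Lemma \ref{spec}, it is represented over the residue field of every closed point of $Y$ at which $z$ is finite.

View $h$ as a rational function on $Y$. By (ii), $G(t,0)\neq 0$, so that $zG$ has a simple zero at $z=0$. Thus $h$ has a simple zero at $y_0$, and no other zero above $z=0$. By \eqref{poles}, the poles of $h$ are those of $z$, and all have even order. The divisor of zeros of $h$ then has even degree, and must contain a closed point $y_1\neq y_0$ of odd degree. The value of $z$ at $y_1$ is finite and nonzero, hence is a root of $G$. The field $E$ that it generates over $F(t)$ has odd degree, and $\xi_z$ is represented over $E$ by Springer's theorem.
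\end{proof}

\subsection{End of the induction}

Let $z\in E$ be as in Lemma \ref{odd}. It is nonzero, and \eqref{identity} defines an element $u\in E$.

\begin{lem}\label{norms}
After refining $V$, both $z$ and $u$ are sums of two squares in $E$.
\end{lem}

\begin{proof}
We check the hypotheses of Proposition \ref{witt} for the pairs $(t,z)$ and $(t,u)$.

The minimal polynomial $G_0$ of $z$ over $F(t)$ is a monic factor of $G$. Its coefficients lie in $\cO(V\times U)$, by normality. For $v\in C$, the real polynomial $G_0(0,\cdot)$ has odd degree, hence has a real root, which is $1$ by Lemma \ref{odd} (ii). By Zariski-density, $G_0(0,1)=0$ in $\cO(V)$. By Lemma \ref{odd} (i), $(0,1)$ is a smooth $F$-point of the curve $\{G_0=0\}$. The values of $z$ and $u$ at this point are $1$ and $\sigma(0)-\partial_tG(0,1)/\partial_zG(0,1)$. Both are regular and positive along $C$, which is hypothesis (i).

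We claim that $C$ has a neighbourhood $\Omega$ in $V(\CC)$ such that, for $v\in\Omega$, the zeros of $G$ in $\PP^1(\RR)\times\RR$ satisfy $|z-1|\leq\eta\min(1,|t|)$. Write $G=(z-1)G_1+tG_2$, with $G_1$ and $G_2$ regular near $V\times\{(0,1)\}$. By Lemma \ref{odd} (i), one has $|G_2|<\eta|G_1|$ for $v$ near $C$ and for $(t,z)$ in an open neighbourhood $N\subset(-1,1)\times\RR$ of $(0,1)$. This proves the claim for the zeros that lie in $N$. By Lemma \ref{odd} (ii), $G$ has no zero on the closed set $\{|z-1|\geq\eta\min(1,|t|)\}\setminus N$ when $v\in C$. This persists for $v$ near $C$, by compactness: the roots $z$ stay bounded because the leading coefficient of $G$ is constant.

Let $X\subset V\times(U\setminus\{0,\infty\})\times\mathbb{G}_m$ be defined by $G_0=0$. Consider a complex point of $X$ above $\Omega$ at which $t$ is real, and at which $z$ or $u$ is real. Since $z^{-1}=1+t(\sigma-u)$, the number $z$ is real in both cases. The claim and \eqref{positive} show that $z>0$ and $u>0$, which gives hypothesis (ii).
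\end{proof}

\begin{proof}[End of the proof of Proposition \ref{simplex}]
We work over $E(x_0,\dots,x_{k-1},w)$. By Lemmas \ref{odd} and \ref{norms}, $\xi_z/z$ is a value of $[x_0,\dots,x_{k-1}]$. By Lemma \ref{norms} and \eqref{leading}, the element $u\,t\xi_0=x_k\,u\,g_\infty s^{d-1}$ is a value of $[x_k]$. By \eqref{identity}, $\hat g$ is a value of $[x_0,\dots,x_k]$, and so is $g=(1+t^2)^{(d-1)/2}\hat g$. Our field has odd degree over $F(x_0,\dots,x_k,w)$, and Springer's theorem concludes.
\end{proof}

\section{An isotropy criterion}\label{s4}

In this section and the next, we assume that the real closed field $\R$ contains $\RR$. Let $\fo\subset\R$ be the convex hull of $\RR$. It is a henselian valuation ring with residue field $\RR$ and divisible value group. We denote the residue map by $x\mapsto\tilde x$. A \emph{complex place} of a field $K\supset\R$ is a place $K\to\CC\cup\{\infty\}$ that extends the residue map of $\fo$. It induces specialization maps $\PP^k(K)\to\PP^k(\CC)$.

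\begin{prop}\label{criterion}
Let $K$ be an extension of $\R$, let $c_0,\dots,c_k\in K^*$, and let $b\in K$. Assume that no complex place of $K$ sends the point $((c_0:\dots:c_k),(1:b))$ of $\PP^k\times\PP^1$ into $\Delta_k\times\PP^1(\RR)$. Then $[c_0,\dots,c_k]$ is isotropic over $K$.
\end{prop}

\begin{proof}
Let $I\subset\R[x_0,\dots,x_k,w_0,w_1]$ be the bihomogeneous prime ideal of our point. It is the kernel of the morphism to $K(T,T')$ given by $x_j\mapsto c_jT$, $w_0\mapsto T'$ and $w_1\mapsto bT'$.

For every $y\in\Delta_k\times\PP^1(\RR)$, there is a bihomogeneous $g\in I$ with coefficients in $\fo$ such that $\tilde g(y)\neq 0$. Otherwise, choose a standard affine chart containing $y$. It would contain our point, and $y$ would define a morphism to $\CC$ from the $\fo$-subalgebra of $K$ generated by the affine coordinates of this point. By the extension theorem for places \cite[VI, \S 4]{ZS}, this morphism would extend to a complex place, contrary to the hypothesis.

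By compactness, finitely many of the $\tilde g$ have no common zero on $\Delta_k\times\PP^1(\RR)$. Square the corresponding polynomials, equalize their bidegrees using powers of $\sum x_j^2$ and $w_0^2+w_1^2$, add them, and multiply the result by $\sum x_j$. We obtain $g\in I$ of bidegree $(d,2e)$ with $d$ odd, whose reduction lies in $\cP_k^+$ when we set $(w_0,w_1)=(1,w)$. The integers $d$ and $e$ may be taken as large as we wish.

Let $\nu$ be the order valuation of the regular local ring at $I$. Some bihomogeneous $g'\in I$ with coefficients in $\fo$ satisfies $\nu(g')=1$. After multiplying it by a monomial in $x_0$ and $w_0$, we may assume that it has bidegree $(d,2e)$. Replacing $g$ by $g+\varepsilon g'$ for a small $\varepsilon\in\RR^*$ if necessary, we ensure that $\nu(g)=1$.

Apply Proposition \ref{simplex} to a ball $C\subset\cP_k^+$ centered at $\tilde g$. Since $\fo$ is henselian, $g\in\cP_k\otimes\fo$ lifts to an $\fo$-point of the \'etale neighbourhood $V$. By Lemma \ref{spec}, $g$ is represented over $\R$. The form $[x_0,\dots,x_k]$, whose coefficients are units for $\nu$, thus takes a value of odd valuation, and must be isotropic over the residue field of $\nu$. This field is purely transcendental over a subfield of $K(T,T')$. Hence $[c_0T,\dots,c_kT]$ is isotropic over a purely transcendental extension of $K(T,T')$, and $[c_0,\dots,c_k]$ is isotropic over $K$.
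\end{proof}

\section{Avoiding the simplex}\label{s5}

We keep the assumption that $\RR\subset\R$. The aim of this section is the following statement.

\begin{prop}\label{avoid}
Let $K$ be a finitely generated extension of $\R$ of transcendence degree $\leq n$, with $n\geq 1$, in which $-1$ is not a square. Let $f=a_1^2+\dots+a_M^2$ be a nonzero sum of squares in $K$. After replacing $K$ by an extension of odd degree, there exist $b\in K$, $c_0\in-fK^{*2}$, and sums of two squares $c_1,\dots,c_n\in K$, such that no complex place sends $((c_0:\dots:c_n),(1:b))$ into $\Delta_n\times\PP^1(\RR)$.
\end{prop}

\subsection{Choice of a model}

Let $A\subset K[T]$ be a finitely generated graded $\fo$-subalgebra. We let $Z(A)$ be the set of ring morphisms $A\to\CC$ that extend the residue map of $\fo$. It is the set of complex points of an affine variety over $\RR$, and the grading endows it with an action of $\CC^*$. If $xT^j\in A$, we say that $x\in K$ has weight $j$, and we also write $x$ for the function defined by $xT^j$ on $Z(A)$.

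We set $B:=\fo[a_1T,\dots,a_MT]$ and $a:=(a_1,\dots,a_M)$. When $\R$ is not archimedean, $f$ may vanish on an irreducible component of $Z(B)$ of dimension $n+1$. We first remedy this.

\begin{lem}\label{model}
After replacing $K$ by an extension of odd degree, there is $c_0\in-fK^{*2}$ such that $c_0T^2$ is integral over $B$, and such that $Z:=Z(B[c_0T^2])$ satisfies:
\begin{enumerate}[(i)]
\item $\dim_{\CC}Z\leq n+1$ and $\dim_{\CC}(Z\cap\{c_0=0\})\leq n$.
\item No point of $Z$ satisfies both $a\in\RR^M\setminus\{0\}$ and $c_0\in\RR_{\geq 0}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cV$ be the set of valuations $\nu$ of $K(T)$, up to equivalence, that extend that of $\R$, are nonnegative on $B$, and for which the residues of some $n+1$ elements $y_0,\dots,y_n$ among the $a_iT$ are algebraically independent over $\RR$. Such a valuation extends the Gauss valuation of the purely transcendental subfield $\R(y_0,\dots,y_n)$, over which $K(T)$ is finite. Therefore $\cV$ is finite, and each $\nu\in\cV$ has the same value group as $\R$, since the latter group is divisible.

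Fix $\nu\in\cV$, and choose $\lambda\in\R^*$ so that $\tau:=fT^2/(\lambda y_0)^2\in K$ is a unit for $\nu$. As $\tau$ is algebraic over $\R(y_1/y_0,\dots,y_n/y_0)$, there is a relation $\sum_j r_j\tau^j=0$, where the $r_j\in\fo[y_0,\dots,y_n]$ are homogeneous of the same degree and one of them is a unit for $\nu$. Let $l$ be the largest index with $\nu(r_l)=0$, and set
$$s:=\sum_{j\geq l}r_j\tau^{j-l}=-\sum_{j<l}r_j\tau^{j-l}.$$
Then $\nu(s)=0$. A valuation ring of $K(T)$ that contains $B$ contains $\tau$ or $\tau^{-1}$, hence contains $s$ and $s\tau$ by one of these two formulas. So $s$ and $s\tau$ are integral over $B$. The element $h_\nu:=s/\lambda$ of $K[T]$ is homogeneous, and $fT^2h_\nu^2=y_0^2\cdot s\cdot s\tau$ is integral over $B$ and is a unit for $\nu$. Multiplying each $h_\nu$ by a power of the corresponding $y_0$, we may assume that they all have the same even degree $D$; we take $D=0$ if $\cV$ is empty.

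For real numbers $(\delta_\nu)_{\nu\in\cV}$, set
$$\Phi:=fT^2\Big((fT^2)^{D/2}+\sum_{\nu\in\cV}\delta_\nu h_\nu\Big)^2.$$
This is a polynomial in the $\delta_\nu$. Its coefficients are integral over $B$, because their squares are. Its constant term is $(fT^2)^{D+1}$, and the coefficient of $\delta_\nu^2$ is a unit for $\nu$. If the $\delta_\nu$ are general, $\Phi$ is thus nonzero, and is a unit for all $\nu\in\cV$. If they are moreover small, one has $|\Phi-1|<1$ at the points of $Z(B[\Phi])$ at which $a$ is a real unit vector. Indeed, these points extend to the integral closure of $B$, the constant term takes the value $1$ there, and the values of the other coefficients are bounded by means of their equations of integral dependence.

Since $D+1$ is odd, there is an extension of odd degree of $K$ that contains an element $c_0$ with $(-c_0T^2)^{D+1}=\Phi$. Then $-c_0/f$ is a nonzero square, $c_0T^2$ is integral over $B$, and (ii) holds.

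Let $\mathfrak{p}$ be a prime ideal of $B[c_0T^2]$ above the maximal ideal of $\fo$, and choose a valuation of $K(c_0,T)$ centered at $\mathfrak{p}$. Elements whose residues are algebraically independent over $\RR$ are algebraically independent over $\R$. The residue field of $\mathfrak{p}$ therefore has transcendence degree $\leq n+1$. If equality holds, the restriction of our valuation to $K(T)$ belongs to $\cV$, so that $c_0T^2\notin\mathfrak{p}$. This proves (i).
\end{proof}

\subsection{General linear forms}

\begin{lem}\label{general}
There are real linear combinations $\ell,\ell',p_1,q_1,\dots,p_n,q_n$ of the $a_i$, with $\ell\neq 0$ in $K$, that have the following property. At a point of $Z$ where $a\neq 0$ and where $\ell$ and $\ell'$ take $\RR$-linearly dependent values, neither of these conditions holds:
\begin{enumerate}[(i)]
\item $c_0\in\RR_{\geq 0}$, and all the $p_i$ and $q_i$ are real.
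\item $c_0=0$, and $p_i=0$ for $2\leq i\leq n$.
\end{enumerate}
\end{lem}

\begin{proof}
We show that the bad choices are contained in a semi-algebraic subset of positive codimension of the space of all choices. If $a\notin\CC\cdot\RR^M$, evaluation at $a$ maps the space of real linear forms onto $\CC$.

To exclude (i), we may rescale by a positive real number and assume that $c_0\in\{0,1\}$. By Lemma \ref{model} (i), this defines a subset of $Z$ of real dimension $\leq 2n$. At a point of it where $a\notin\CC\cdot\RR^M$, the reality of the $p_i$ and $q_i$ and the dependence of $\ell$ and $\ell'$ together have codimension $2n+1$ in the space of choices. A general choice thus excludes all such points. If $a=\lambda a'$ with $a'\in\RR^M\setminus\{0\}$ and $c_0\in\RR_{\geq 0}$, then $\lambda\notin\RR$ by Lemma \ref{model} (ii). Condition (i) then forces the $2n$ forms $p_i$ and $q_i$ to vanish. This does not happen for a general choice, as the image of $Z\setminus\{a=0\}$ in $\PP^{M-1}(\CC)$ has dimension $\leq n<2n$.

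By Lemma \ref{model}, the image of $Z\cap\{c_0=0,\ a\neq 0\}$ in $\PP^{M-1}(\CC)$ is a projective variety of dimension $\leq n-1$ without real points. General forms $p_2,\dots,p_n$ have finitely many common zeros on it, and general forms $\ell,\ell'$ take $\RR$-linearly independent values at each of them. This excludes (ii).
\end{proof}

Set $b:=\ell'/\ell$. Since $1+b^2\neq 0$, we may define $b_1:=1/(1+b^2)$ and $b_2:=b/(1+b^2)$, to which we give weight $0$. They satisfy
\begin{equation}\label{circle}
b_1^2+b_2^2=b_1,\qquad b_2\ell=b_1\ell',\qquad(1-b_1)\ell=b_2\ell'.
\end{equation}

\subsection{Merging the linear forms in pairs}

Suppose given $c_1,\dots,c_j\in K$ such that
$$A_j:=B[b_1,b_2,c_0T^2,\dots,c_jT^2]$$
is integral over $B[b_1,b_2]$. We let $Z_j\subset Z(A_j)$ be the set of points at which $b_1$ and $b_2$ are real and $a\neq 0$. By integrality, all the generators of positive weight vanish where $a=0$, and $Z_j\cap\{\|a\|=1\}$ is compact. Consider the two properties:
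\begin{itemize}
\item[(I$_j$)] No point of $Z_j$ satisfies $c_i\in\RR_{\geq 0}$ for all $i\leq j$ and $p_i,q_i\in\RR$ for all $i>j$.
\item[(II$_j$)] No point of $Z_j$ satisfies $c_i=0$ for all $i\leq j$ and $p_i=0$ for all $i>j+1$.
\end{itemize}
By \eqref{circle} and Lemma \ref{general}, both hold for $j=0$.

\begin{lem}\label{merge}
Let $1\leq j\leq n$, and assume {\rm(I$_{j-1}$)} and {\rm(II$_{j-1}$)}. After replacing $K$ by an extension of odd degree, there is a sum of two squares $c_j\in K$ such that $c_jT^2$ is integral over $A_{j-1}$, such that {\rm(I$_j$)} holds, and such that {\rm(II$_j$)} holds if $j<n$.
\end{lem}

\begin{proof}
Consider the polynomial map $\pi:=(b_1,b_2,c_0,\dots,c_{j-1},p_{j+1},\dots,p_n)$. By (II$_{j-1}$), compactness and homogeneity, $\|a\|$ is bounded on $Z_{j-1}$ by a constant multiple of $\sum_{i<j}|c_i|^{1/2}+\sum_{i>j}|p_i|$. The fibers of $\pi$ on $Z(A_{j-1})$ above points with real $(b_1,b_2)$ are therefore compact complex affine varieties: they are finite.

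The function $\rho:=\sum_{i<j}c_i+\sum_{i>j}(p_i^2+q_i^2)$ has weight $2$. Define
$$S:=\big\{y\in Z_{j-1}\mid c_i(y)\in\RR_{\geq 0}\text{ for }i<j,\ \ p_i(y),q_i(y)\in\RR\text{ for }i>j,\ \ \rho(y)=1\big\}.$$
This set is compact, and is stable under complex conjugation and under $-1\in\CC^*$. The map $\pi$ is real on $S$ and has finite fibers, so that Lemma \ref{approx} applies. By (I$_{j-1}$), the functions $\sqrt{-1}\Ima(p_j)$ and $\sqrt{-1}\Ima(q_j)$ have no common zero on $S$, so the sum of their squares is negative. Approximate them by real polynomials $\alpha$ and $\beta$ in the generators of $A_{j-1}$. Both functions are odd under $-1\in\CC^*$, so we may discard the monomials of even weight. Multiplying the remaining ones by powers of $\rho$, we may assume that $\alpha$ and $\beta$ are homogeneous of the same odd weight $m$, and that
\begin{equation}\label{negative}
\alpha^2+\beta^2\text{ has negative real part on }S.
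\end{equation}

If $j<n$, let $S'\subset Z_{j-1}$ be defined by $c_0=\dots=c_{j-1}=0$, by $p_{j+1}=1$, and by $p_i=0$ for $i>j+1$. This semi-algebraic set has dimension $\leq 1$, because $\pi$ maps it to a circle with finite fibers. Add to $\alpha$ and $\beta$ small and general real multiples of $p_{j+1}^m$. This preserves \eqref{negative}, and ensures that neither of the functions $\alpha\pm\sqrt{-1}\beta$ vanishes on $S'$. Thus $\alpha^2+\beta^2$ has no zero on $S'$.

As $m$ is odd, an extension of odd degree of $K$ contains an element $c_j$ such that $(c_jT^2)^m=\alpha^2+\beta^2$, and $c_j$ is a sum of two squares there. A point of $Z_j$ restricts to a point of $Z_{j-1}$. At a point violating (I$_j$), one would have $\rho>0$ by (II$_{j-1}$). Rescaling by a positive real number would give a point of $S$ with $\alpha^2+\beta^2=c_j^m\geq 0$, contradicting \eqref{negative}. If $j<n$, at a point violating (II$_j$), one would have $p_{j+1}\neq 0$ by (II$_{j-1}$). Rescaling would give a zero of $\alpha^2+\beta^2$ on $S'$.
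\end{proof}

\begin{proof}[Proof of Proposition \ref{avoid}]
Applying Lemma \ref{merge} $n$ times, we obtain $c_1,\dots,c_n$ satisfying (I$_n$). Suppose that a complex place sends $((c_0:\dots:c_n),(1:b))$ into $\Delta_n\times\PP^1(\RR)$. It takes finite real values on $b_1$ and $b_2$. Let $a_i$ have minimal valuation among $a_1,\dots,a_M$. By integrality, the substitution $T\mapsto 1/a_i$ maps $A_n$ into the valuation ring of the place. We obtain a point of $Z_n$ at which $(c_0,\dots,c_n)$ is a complex multiple, possibly zero, of a point of $\Delta_n$. Using the action of $\CC^*$, we can make all the $c_j$ real and nonnegative. This contradicts (I$_n$).
\end{proof}

\section{Proof of the main theorem}\label{s6}

\subsection{The bound on the number of squares}

\begin{proof}[Proof of Theorems \ref{main} and \ref{pyth}]
Let $f$ be a nonzero sum of squares in $K$. We may assume that $K$ is finitely generated over $\R$. If $-1$ is a square in $K$, every element is a sum of two squares; we assume that it is not.

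Suppose first that $\RR\subset\R$. Let $b$ and $c_0,\dots,c_n$ be given by Proposition \ref{avoid}, in an extension $K'$ of $K$ of odd degree. Discarding the $c_j$ that vanish, we may apply Proposition \ref{criterion}. It shows that a subform of $\langle-f,-f\rangle\perp 2n\times\langle 1\rangle$ is isotropic over $K'$. By Springer's theorem, there is a nontrivial relation
$$f\cdot(y_1^2+y_2^2)=g_1^2+\dots+g_{2n}^2$$
in $K$. If $(y_1,y_2)\neq(0,0)$, we may divide by the nonzero sum of two squares $y_1^2+y_2^2$, and $f$ is a sum of $2n$ squares. Otherwise, $2n\times\langle 1\rangle$ is isotropic, hence represents $f$.

In general, choose a real closed field $\R'$ containing both $\R$ and $\RR$, for instance a sufficiently saturated elementary extension of $\RR$. As $\R$ is algebraically closed in $K$, the ring $K\otimes_{\R}\R'$ is a domain, and its fraction field has transcendence degree $\leq n$ over $\R'$. By the first case, $fg_0^2=g_1^2+\dots+g_{2n}^2$ for some $g_j\in K\otimes_{\R}\R'$ with $g_0\neq 0$. Expand the $g_j$ in a basis of $K$ over $\R$. The conditions on their finitely many nonzero coordinates are polynomial equations and inequations with coefficients in $\R$. Having a solution in $\R'$, they have one in $\R$, by the Tarski--Seidenberg principle \cite[Proposition 4.1.1]{BCR}.

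This proves Theorem \ref{pyth}. Theorem \ref{main} follows, since a positive semidefinite polynomial is a sum of squares in $\R(X_1,\dots,X_n)$ \cite{Artin}.
\end{proof}

\subsection{Uniformity}

\begin{proof}[Proof of Corollary \ref{degrees}]
Otherwise, for every integer $D$, there would be a real closed field $\R_D$ and a positive semidefinite $f_D\in\R_D[X_1,\dots,X_n]$ of degree $\leq d$ that admits no such identity in degree $\leq D$. The $f_D$ define a polynomial $f$ over a nonprincipal ultraproduct of the $\R_D$, which is real closed. By \L o\'s's theorem, $f$ is positive semidefinite and admits no such identity in any degree. This contradicts Theorem \ref{main}.
\end{proof}

\end{document}
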